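\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\newcommand{\est}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Oh}{O(h^\infty)}
\newcommand{\D}{\mathcal D}
\newcommand{\Rm}{\mathcal R}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Propagation of singularities of waves at diffractive edges and corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the diffractive theorem of Melrose and Taylor to boundary faces of any codimension. On a manifold with corners, with Dirichlet or Neumann condition, we define diffractive points by a condition on the curvature vector of the face. We prove that smooth and Sobolev singularities propagate along rays which leave the face at every such point. This answers a question of Vasy. The condition is optimal for corners without obtuse angles. The proof combines a commutator which preserves the boundary condition with the absence of eigenvalues for a Stark operator on a cone.
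\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Framework}
We study waves which graze a curved edge. Let $M$ be a compact smooth manifold with corners of dimension $d$, and let $g$ be a Riemannian metric, smooth up to the boundary. Let $P=-\Delta_g$, with Dirichlet or Neumann boundary condition. We consider finite energy solutions of
\begin{equation}\label{wave}
\Box u=\d_t^2u+Pu=0\quad\text{in }\R\times M .
\end{equation}

If $\d M$ is smooth, singularities do not creep along a strictly convex obstacle. This is the diffractive theorem of Melrose~\cite{Me} and Taylor~\cite{Tay}; see also Melrose--Sj\"ostrand~\cite{MS} and H\"ormander~\cite[Chapter 24]{Ho}. With corners, propagation along generalized broken bicharacteristics was proved by Lebeau~\cite{Le} for analytic singularities, and by Vasy~\cite{Va} for smooth and Sobolev singularities. These curves may glide along a face of codimension at least two, whatever its curvature. In the introduction of~\cite{Va} (arXiv version), Vasy asks whether diffractive phenomena allow the theorem to be strengthened at certain points of such faces. The problem is also recorded as open by Pham~\cite{Ph}. The improvement of Melrose--Vasy--Wunsch~\cite{MVW} is of another kind: it measures the strength of the wave produced by a ray which hits a corner transversally. We know of no earlier diffractive theorem at glancing points of a general edge.

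Our starting point is the work of Cornilleau and Robbiano~\cite{CR} on the Zaremba problem. At the jump of the boundary condition they use test operators which preserve this condition, so that boundary terms vanish although the traces are not known to be bounded. At diffractive points of a smooth face they test the growth of the normal momentum to show that no energy stays on the boundary. In the Neumann case the resulting boundary term has no sign, and they control it at the Airy scale, adapting Tataru~\cite{Tat}. We combine these two devices at a corner.

\subsection{Geometry}

\paragraph{Faces and cones.}
Near a point of an open face $Y$ of codimension $k$ we use coordinates $z=(x,y)\in[0,\infty)^k\times\R^{d-k}$ with $Y=\{x=0\}$. A dot denotes the metric, which identifies vectors and covectors. Let $\nu_i=\nabla x_i$. For $I\subset\{1,\dots,k\}$, let $N_I$ be the span of the $\nu_i$, $i\in I$, let $Q_I$ be the orthogonal projection on $N_I$, and let $P_I=1-Q_I$. In the normal space $N=N_{\{1,\dots,k\}}$ we have the cones
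\begin{gather*}
K=\{s:\ \nu_i\cdot s\ge0\text{ for all }i\},\qquad K^*=\Big\{\sum\lambda_i\nu_i:\ \lambda_i\ge0\Big\},\\
\mathcal C(K)=\Big\{e:\ \text{for every }I\ne\emptyset,\ Q_Ie=\sum_{i\in I}\lambda_i^I\nu_i\text{ with all }\lambda_i^I>0\Big\}.
\end{gather*}
We set $K_I=\{s\in N_I:\ \nu_i\cdot s\ge0,\ i\in I\}$. If $e\in\mathcal C(K)$, then $Q_Ie\in\mathcal C(K_I)$.

\paragraph{Rays.}
We write $\WF^r(u)$, $0<r\le\infty$, for the b-wave front set $\WF_b^{1,r}(u)$ of~\cite{Va}. In the interior it is the $H^{1+r}$ wave front set. The compressed characteristic set has two halves, exchanged by complex conjugation. We work in the half $\Sigma$ associated with $e^{-it\sqrt P}$.

Modulo dilations, a point of $\Sigma$ over $Y$ is $q=(t,z,\xi)$ with $\xi\in T_zY$ and $|\xi|\le1$. It is \emph{hyperbolic} if $|\xi|<1$ and \emph{glancing} if $|\xi|=1$. Over the interior $|\xi|=1$, and these points count as glancing. A \emph{ray} is a generalized broken bicharacteristic~\cite[Definition 1.1]{Va}, parametrized by $t$. We use the following facts from~\cite{Le,Va}.
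\begin{description}
\item[(R1)] At a glancing time, a smooth function $f(z)$ has derivative $\xi\cdot\nabla f$ along the ray. If the vector field $X$ is tangent to all faces, then $X\cdot\xi$ is continuous along the ray, and its derivative at a glancing time is $\nabla X(\xi,\xi)=\xi\cdot\nabla_\xi X$.
\item[(R2)] A hyperbolic time over $Y$ is isolated among the times spent over $Y$.
\item[(R3)] Rays are equicontinuous. Concatenations and uniform limits of rays are rays.
\item[(V)] If $\Box u=f\in L^2$, then $\WF^r(u)\setminus\WF_b(f)$ is a union of rays, maximally extended outside $\WF_b(f)$. If $u$ vanishes in the past and $f$ has $r$ b-derivatives in $L^2$, then $\WF^r(u)=\emptyset$.
\end{description}

\paragraph{Diffractive points.}
At a glancing point over $Y$, let $\kappa\in N$ be the acceleration in $M$ of the geodesic of $Y$ with velocity $\xi$. Thus
\begin{equation}\label{kappa}
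\nabla^2x_i(\xi,\xi)=-\nu_i\cdot\kappa .
\end{equation}

\begin{definition}
A glancing point over a face of codimension $k\ge1$ is \emph{diffractive} if $e\cdot\kappa<0$ for some $e\in\mathcal C(K)$. The set of these points is denoted by $\D_k$.
\end{definition}

The set $\D_k$ is open among the glancing points of codimension $k$. Here are three explicit cases.
\begin{itemize}
\item If $k=1$, the condition is $\nu_1\cdot\kappa<0$, which is the classical one.
\item If $k=2$, then $\mathcal C(K)$ is the interior of $K\cap K^*$, and one of these two cones contains the other. The condition is $\kappa\notin K\cup K^*$.
\item If no dihedral angle is obtuse, that is $\nu_i\cdot\nu_j\le0$ for $i\ne j$, the inverses of the Gram matrices $(\nu_i\cdot\nu_j)_{i,j\in I}$ have nonnegative entries. Then $\mathcal C(K)$ is the interior of $K$, and the condition is $\kappa\notin K^*$.
\end{itemize}
For example, consider the exterior of two overlapping obstacles in $\R^3$ with positive curvature and transversal boundaries. Along their common edge $\nu_1\cdot\kappa<0$ and $\nu_2\cdot\kappa<0$, so every glancing point of the edge is diffractive.

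\subsection{Statement of Theorems}

\begin{theorem}\label{main}
Let $u$ be a finite energy solution of~\eqref{wave}, with Dirichlet or Neumann condition, and let $0<r\le\infty$. Then $\WF^r(u)$ is a union of rays $\gamma(t)=(t,z(t),\xi(t))$, $t\in\R$, with the following property. If $\gamma(t_0)$ is a diffractive point over a face $Y$ of any codimension, there is $c>0$ such that
\[
\operatorname{dist}(z(t),Y)\ge c\,(t-t_0)^2\quad\text{for $t$ near $t_0$.}
\]
\end{theorem}

By the next result, the set of diffractive curvature vectors cannot be enlarged for corners without obtuse angles.

\begin{theorem}\label{sharp}
Let $K\subset\R^k$ be a simplicial cone and $\kappa\in K^*$. There is a manifold $M$ with a circular face $Y$, with normal cone $K$ and curvature vector $\kappa$, on which for either boundary condition some solution has a nonempty wave front set consisting of rays which glide along $Y$ for all time.
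\end{theorem}

\begin{remark}
For an obtuse edge, neither theorem covers $\kappa\in K\setminus K^*$. On a circular edge of a solid of revolution with $\kappa$ interior to $K$, the gliding ray is a limit of inscribed regular polygons, whose contacts are all hyperbolic. It is therefore natural to leave these points out, but we do not prove that this ray carries singularities.
\end{remark}

The proof is organized as follows. In Section~\ref{S2} we state the main estimate, Proposition~\ref{escape}, and set up a commutator calculus. In Section~\ref{S3} we introduce convex weights which make the normal field $e$ tangent to the boundary within layers of width $h^{2/3}$. The commutator may be negative in some of these layers. In Section~\ref{S4} we correct it there, using a Stark operator on a cone in place of the Airy operator, and we prove Proposition~\ref{escape}. Both theorems are proved in Section~\ref{S5}. Appendix~\ref{AA} contains the construction of the weights, and Appendix~\ref{AB} the study of the Stark operator.

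Besides~\cite{CR}, we borrow from $N$-body scattering, whose analogy with corners is stressed in~\cite{Va}. We use Mourre's method~\cite{Mo}, the convex functions of Graf~\cite{Gr} and Yafaev~\cite{Ya}, and the exponential bounds of Froese--Herbst~\cite{FH}. For Stark Hamiltonians without boundary, see Herbst--M\o ller--Skibsted~\cite{HMS}.

\section{Semiclassical formulation}\label{S2}

\subsection{Notations and main estimate}
Fix a diffractive point over $z_0\in Y$ with velocity $\xi_0$. Set $F=-2\kappa$ and choose $e=\sum a_i\nu_i(z_0)\in\mathcal C(K)$ with $F\cdot e>0$. All the $a_i$ are positive.

After a change of $y_1$ we have $\det g=1$. We extend $g$ from a small neighborhood of $z_0$ to $\Omega=[0,\infty)^k\times\R^{d-k}$. The extension has determinant $1$, is constant outside a compact set, and is so close to $g(z_0)$ that $e(z)=\sum a_i\nu_i(z)$ satisfies the inequalities defining $\mathcal C(K)$ at every $z$. Until Section~\ref{S5} we work on $\Omega$. Each face $\{x_i=0\}$ may carry either boundary condition, independently of the others.

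Let $V\subset H^1(\Omega)$ be the form domain, with $\|v\|_V^2=\|v\|^2+\|hDv\|^2$, and let $V^*$ be its dual. We write $H=h^2P$, and $H(v,v')$ for the associated form. Inner products are linear in the first argument. We set
\[
\hbar=h^{1/3},\qquad\ell=h^{2/3},\qquad s=x/\ell,\qquad n_i=\nu_i\cdot hD .
\]
The letter $W$ stands for any of the operators $z_1,\dots,z_d,hD_{y_1},\dots,hD_{y_{d-k}}$, and $W(z,\xi)$ for its symbol. Let $SY$ be the unit tangent bundle of $Y$.

\begin{definition}
An \emph{$\eps$-packet} at $(z,\xi)\in SY$ is a bounded family $u_h\in L^2(\Omega)$ such that $u_h=1_{|H-1|\le\eps}u_h$ and, for every $W$, $\|1_{|W-W(z,\xi)|>\eps}u_h\|=\Oh$.
\end{definition}

\begin{proposition}\label{escape}
There are a neighborhood $\mathcal U$ of $(z_0,\xi_0)$ in $SY$ and $T,C,\eps_0>0$ with the following property. If $\eps<\eps_0$ and $u_h,\tilde u_h$ are $\eps$-packets at two points of $\mathcal U$, then
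\[
(e^{-itH/h}u_h|\tilde u_h)=\Oh\quad\text{uniformly for }C\sqrt\eps\le t\le T .
\]
\end{proposition}

\subsection{Commutator calculus}
A \emph{coefficient} is a family of functions with $|\d^\alpha b|\le C_\alpha\ell^{-|\alpha|}$ for all $\alpha$. Let $\mathcal V$ be the set of real vector fields tangent to all faces whose components are coefficients. For $X\in\mathcal V$, the operator
\[
\Theta_X=-ih\big(X+\tfrac12\dv X\big)
\]
is self-adjoint, and $e^{i\tau\Theta_X}v=J^{1/2}\,v\circ\exp(h\tau X)$, where $J$ is the Jacobian. This group preserves $V$.

A family $f=f_h\in C_0^\infty(\R)$ is \emph{moderate} if it is supported in a fixed compact set and $|f^{(j)}|\le C_jh^{-C}$ for all $j$. For $\Theta=\Theta_X$ or $\Theta=W$ we set
\[
f\est\Theta=(2\pi)^{-1}\int_{|\tau|\le1/\hbar}\hat f(\tau)e^{i\tau\Theta}d\tau .
\]
We also allow $f$ to contain an additive constant $O(h^{-C})$, which acts as a scalar. On $L^2$ we have $f\est\Theta=f(\Theta)+\Oh$. We write $\ad_\Theta S=[\Theta,S]$.

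\begin{lemma}\label{calc}
Let $S$ be $H:V\to V^*$, or $\psi(H):V^*\to V$ with $\psi\in C_0^\infty(\R)$. Then $\ad^j_{\Theta_X}S=O(\hbar^j)$ and $\ad_W^jS=O(h^j)$. For moderate $f$ and every $n$,
\begin{equation}\label{exp}
f\est\Theta S=\sum_{j<n}\frac1{j!}(\ad_\Theta^jS)f^{(j)}\est\Theta+O(\hbar^nh^{-C}),
\end{equation}
with $C$ independent of $n$.
\end{lemma}
\begin{proof}
Let $|\tau|\le1/\hbar$. Rescaling $z$ by $\ell$, we see that the entries of the differential of $\exp(h\tau X)$ are coefficients, uniformly in $\tau$. So $e^{i\tau\Theta_X}$ is uniformly bounded on $V$ and on $V^*$. After a change of variables, $e^{i\tau\Theta_X}He^{-i\tau\Theta_X}$ is a quadratic form in $(v,hDv)$ whose entries are smooth functions of $\hbar\tau$ with bounded derivatives. For $W$ the same holds with $h\tau$. This gives the bounds for $H$. The resolvent identity and the Helffer--Sj\"ostrand formula transfer them to $\psi(H)$. Finally, write $e^{i\tau\Theta}S=(e^{i\tau\Theta}Se^{-i\tau\Theta})e^{i\tau\Theta}$, apply Taylor's formula to the first factor and integrate against $\hat f$.
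\end{proof}

\subsection{A priori estimates on packets}
From now on $\lambda=p\log(1/h)$, where $p$ is fixed but arbitrary. Estimates hold for $h$ small, depending on $p$. The constants $C$ and $T$ below do not depend on $p$, and $C$ does not depend on $\rho$.

\begin{lemma}\label{packets}
Let $u_h$ be a $\rho$-packet at $(z',\xi')\in SY$, with $\rho$ small. Let $\Theta=\Theta_X$, where $X\in\mathcal V$ is pointwise a combination of the $\nu_i$.
\begin{description}
\item[i)] There is $T=T(\rho)>0$ such that $e^{-itH/h}u_h$ is a $2\rho$-packet, uniformly for $|t|\le T$.
\item[ii)] Let $w$ be moderate, with $\|w^{(j)}(\Theta)u_h\|\le C_j\lambda^j\|w(\Theta)u_h\|+\Oh$ for all $j$. Then $v=w\est\Theta u_h$ is $\Oh$ in $H^1$ outside $\{|z-z'|\le C\rho\}$, and
\[
\|(hD-\xi')v\|\le C\sqrt\rho\,\|v\|+\Oh .
\]
\item[iii)] $\|1_{|\Theta|>C\sqrt\rho}\,u_h\|=\Oh$.
\end{description}
\end{lemma}
\begin{proof}
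Let $0\le\psi\le1$ be smooth, supported in $[1-2\rho,1+2\rho]$ and equal to $1$ on $[1-\rho,1+\rho]$.

i) Take $0\le m\le1$ smooth, equal to $0$ within distance $\rho$ of $W(z',\xi')$ and to $1$ beyond distance $2\rho$. Let $v=e^{\lambda m(W)}e^{-itH/h}u_h$. Formula~\eqref{exp} with $S=H\psi(H)$ gives
\[
\|ih\d_tv-Sv\|\le C_\rho h\lambda\|v\|+\Oh .
\]
Hence $\|v(t)\|\lesssim e^{C_\rho\lambda|t|}$. For $|t|\le1/(2C_\rho)$, the part of $e^{-itH/h}u_h$ on which $m(W)=1$ is $O(h^{p/2})$.

ii) We first show that $v$ is localized. By~\eqref{exp} with $W=z_j$, the function $u_h=\psi(H)u_h$ is $\Oh$ in $H^1$ outside $\{|z-z'|\le C\rho\}$. The operator $w\est\Theta$ moves supports by $O(\ell)$. This gives the first assertion.

The commuting fields $Z=(\tanh(s_i)\d_{x_i},\d_{y_j})$ generate $\mathcal V$ over the coefficients. Let $\mathcal H^j$ have the norm $\sum_{|\alpha|\le j}\|\Theta_Z^\alpha v\|$. As in Lemma~\ref{calc}, an $n$-fold commutator of $(1+H)^{-1}$ with the $\Theta_Z$ is $O(\hbar^n)$ from $L^2$ to $V$, and hence from $\mathcal H^j$ to $\mathcal H^{j+1}$. Let $W=hD_{y_l}$. Writing $\psi(H)=(1+H)^{-j}\psi_j(H)$, we get $\ad_W^n\psi(H)=O(\hbar^n)$ from $L^2$ to every $\mathcal H^j$.

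For $|\tau|\le1/\hbar$ the flow preserves $\mathcal V$, so $e^{i\tau\Theta}$ is bounded on $\mathcal H^j$. We also have $[W,\Theta_X]=-i\hbar\Theta_{\ell\d_{y_l}X}$. Duhamel's formula then gives $\ad_W^ne^{i\tau\Theta}=O(\hbar^n\est\tau^n)$ from $\mathcal H^n$ to $L^2$. Thus $\ad^n_W(w\est\Theta\psi(H))=O(\hbar^nh^{-C'})$ on $L^2$, with $C'$ independent of $n$. Expanding this operator as in~\eqref{exp}, we find $1_{|W-W(z',\xi')|>2\rho}v=\Oh$.

Next, \eqref{exp} and the assumption on $w$ give $\|v-\psi(H)v\|_V\lesssim\hbar\lambda\|v\|+\Oh$. Therefore $H(v,v)\le(1+3\rho)\|v\|^2+\Oh$. Freeze the metric at $z'$. Since $\xi'$ is tangent to $Y$, the operator $\xi'\cdot hD$ involves only $hD_y$. The localization of $v$ yields
\[
\|(hD-\xi')v\|^2=\|hDv\|^2-2(\xi'\cdot hDv|v)+\|v\|^2\le C\rho\|v\|^2+\Oh .
\]

iii) Since $\nu_i(z')\cdot\xi'=0$, the function $v$ of ii) satisfies $\|\Theta v\|\le C_0\sqrt\rho\|v\|+\Oh$. Take $w=e^{\lambda m}$, where $0\le m\le1$, $m=0$ on $[-2C_0\sqrt\rho,2C_0\sqrt\rho]$ and $m=1$ outside twice this interval. Then
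\[
\|1_{|\Theta|>2C_0\sqrt\rho}\,v\|\le\tfrac12\|v\|+\Oh ,
\]
so $\|v\|\le2\|u_h\|+\Oh$. Hence $1_{|\Theta|>4C_0\sqrt\rho}\,u_h=O(h^p)$.
\end{proof}

\section{Weights and model operator}\label{S3}

We identify $N$ with $\R^k$ by $s_i=\nu_i\cdot s$, so that $K=[0,\infty)^k$. We write $\|s\|_I=\max_{i\in I}s_i$ and $\|s\|=\max_is_i$. For a function $\varphi(z,s)$ we set $\varphi_i=\d_{s_i}\varphi$. The symbols $\nabla\varphi$, $\Delta\varphi$, $\varphi''$ refer to the variable $s$ and to the Euclidean structure of $N$ at $z$:
\[
\nabla\varphi=\sum\varphi_i\nu_i,\qquad\varphi''(\xi,\xi)=\sum\varphi_{ij}(\nu_i\cdot\xi)(\nu_j\cdot\xi).
\]

\begin{definition}
A \emph{weight} is a smooth function $\varphi$ on $\Omega\times K$, convex in $s$, such that
\begin{description}
\item[a)] $\nu_j\cdot\nabla\varphi=\nu_j\cdot\nabla\Delta\varphi=0$ on $\{s_j=0\}$;
\item[b)] $\varphi_i$ and all its derivatives are bounded, and $\varphi_{ij}$ and all its derivatives are $O(\est{s_i}^{-3/2})$.
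\end{description}
\end{definition}

The next two lemmas are proved in Appendix~\ref{AA}.

\begin{lemma}\label{w1}
Let $\sigma\ge1$. There are a weight $\varphi^1$ and a partition of unity $(\theta_I)$ such that
\begin{gather*}
\nabla\varphi^1=\sum_I\theta_IP_Ie,\qquad|\Delta^2\varphi^1|\le C\sigma^{-3},\\
\supp\theta_I\subset\{\|s\|_I\le R_{|I|},\ s_j\ge L_{|I|}\text{ for }j\notin I\}.
\end{gather*}
Here $L_0=1$, the number $R_l$ is determined by $\sigma,L_0,\dots,L_{l-1}$, and $L_l\ge1$ may then be prescribed arbitrarily. The constant $C$ is independent of these choices.
\end{lemma}

\begin{lemma}\label{w2}
There is a weight $\Phi$ such that
\[
\Phi''(\xi,\xi)\ge c\sum\est{s_i}^{-3/2}(\nu_i\cdot\xi)^2,\quad
\nu_i\cdot\nabla\Phi\ge c\min(s_i,1),\quad
|\nabla\Phi-e|\le C\sum\est{s_i}^{-1/2}.
\]
\end{lemma}

Now let $K$ be any Euclidean simplicial cone, with Dirichlet or Neumann condition on each face. Let $\mathcal F$ be the set of compactly supported elements of the domain of its Laplacian. The model operator is $H_K=-\Delta-F\cdot s$, defined on $\mathcal F$. The following result is proved in Appendix~\ref{AB}.

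\begin{proposition}\label{stark}
Assume that $F\cdot e>0$ for some $e\in\mathcal C(K)$. For all $R,\eps>0$ there are $R'\ge R$ and a self-adjoint operator $G^0$ of finite rank, whose range consists of elements of $\mathcal F$ supported in $\{\|s\|\le R'\}$, such that for all $v\in H^1(\{\|s\|\le R'\})$,
\[
\int_{\|s\|\le R}|v|^2\le2\Im(v|H_KG^0v)+\eps\int_{\|s\|\le R}|\nabla v|^2+\eps\int_{\|s\|\le R'}|v|^2 .
\]
\end{proposition}

\section{Positive commutator estimate}\label{S4}

\subsection{Action of the Hamiltonian}
Given a weight $\varphi$, we set
\[
X=\sum\varphi_i(z,x/\ell)\,\nu_i,\qquad\Theta=\Theta_X,\qquad B=ih^{-1}[H,\Theta].
\]
By a) and b), $X\in\mathcal V$. Differentiating the form $H$ along the flow, we obtain
\begin{equation}\label{B}
B(v,v)=h^2\Re\int\big(2\nabla X(\nabla v,\nabla\bar v)+v\,\nabla\dv X\cdot\nabla\bar v\big).
\end{equation}
There is no boundary term. Moreover
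\begin{align}
\nabla X(\xi,\xi)&=\ell^{-1}\varphi''(\xi,\xi)+\sum\varphi_i\nabla^2x_i(\xi,\xi)+\sum(\xi\cdot\nabla_z\varphi_i)(\nu_i\cdot\xi),\label{dX}\\
\nabla\dv X&=\ell^{-2}\nabla\Delta\varphi+\ell^{-1}b,\label{ddX}
\end{align}
where the components of $b$ are coefficients. We use the norm
\[
\nn v^2=\|v\|_V^2+\ell^{-1}\sum\|\est{s_i}^{-3/4}n_iv\|^2 .
\]

\begin{lemma}\label{higher}
For $j\ge1$ we have $|((\ad_\Theta^jH)v|v')|\le C_jh\hbar^{j-1}\nn v\,\nn{v'}$.
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the module over the coefficients generated by $1$, the $hD_{z_l}$ and the $\hbar^{-1}\est{s_i}^{-3/4}n_i$. Then $\|Lv\|\lesssim\nn v$ for $L\in\mathcal L$. By \eqref{B}--\eqref{ddX}, property b) and $h\ell^{-2}=\hbar^{-1}$, the form $B$ is a finite sum of forms $(Lv|L'v')$ with $L,L'\in\mathcal L$. We have
\[
[\ell X,n_i]=-\sum_{j,l}(\nu_i\cdot\nu_l)\varphi_{jl}\,n_j+\ell\,b'\cdot hD,\qquad[\ell\dv X,hD]=\hbar b'',
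\]
where $b',b''$ are coefficients. By b), it follows that $[\hbar^{-1}\Theta,\mathcal L]\subset\mathcal L$. Since $\ad_\Theta H=ihB$, the lemma follows by induction.
\end{proof}

\begin{proposition}\label{mourre}
There are a weight $\varphi$, constants $c,C,\rho_0>0$, and self-adjoint operators $G$, uniformly bounded on $L^2$ and on $(V,\nn\cdot)$, such that
\[
B(v,v)+2\ell^{-1}\Im H(v,Gv)\ge c\nn v^2-C\|(hD-\xi_0)v\|^2
\]
for $h$ small and all $v\in V$ supported in $\{|z-z_0|\le\rho_0\}$.
\end{proposition}

\subsection{Boundary layers}
In this section $v\in V$ is supported in $\{|z-z_0|\le\rho\}$. We denote by $\Rm$ any quantity bounded by
\[
C(\rho+\hbar)\nn v^2+C\|(hD-\xi_0)v\|\,\nn v ,
\]
where $C$ may depend on all our choices, but not on $\rho$, $h$, $v$.

\begin{lemma}\label{layer}
Assume that $F\cdot Q_Ie>0$ at $z_0$. For all $R,\eps>0$ there are $L\ge1$ and self-adjoint operators $G_I$, uniformly bounded on $L^2$ and on $(V,\nn\cdot)$, such that
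\[
\int_{\{\|s\|_I\le R,\ s_j\ge L\text{ for }j\notin I\}}|v|^2\le2\ell^{-1}\Im H(v,G_Iv)+\eps\nn v^2+\Rm .
\]
\end{lemma}
\begin{proof}
Write $z=(x_I,\tilde z)$. Near $z_0$ we replace $\tilde z$ by $y'=\tilde z-\sum_{i\in I}b_i(\tilde z)x_i$, where the $b_i$ are chosen so that $dx_i\cdot dy'=0$ on $\{x_I=0\}$ for $i\in I$. For $j\notin I$, let $x_j'$ be the component of $y'$ which replaces $x_j$, and let $s_j'=x_j'/\ell$. We multiply functions by the square root of the Jacobian, so that the measure is $dx_Idy'$. This changes $H(v,v')$ by $O(h)\|v\|_V\|v'\|_V$.

Let $r_0(y')+\sum_{i\in I}x_ir_i(y')+O(|x_I|^2)$ be the $y'$ block of the dual metric. In the new coordinates $\xi_0=(0,\eta_0)$. The curvature vector of the face $\{x_I=0\}$ in the direction $\xi_0$ is $Q_I\kappa$. Hence
\begin{equation}\label{force}
\sum_{i\in I}s_ir_i(\eta_0,\eta_0)=2Q_I\kappa\cdot s=-Q_IF\cdot s\quad\text{at }z_0 .
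\end{equation}

Apply Proposition~\ref{stark} to the cone $K_I$ at $z_0$, with the force $Q_IF$, the given $R$, and a small $\eps'$. We let $G^0$ act in the variable $s_I$. Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$. Set
\[
G_I=\beta(y')G^0,\qquad\beta=\chi_0(y')\prod_{j\notin I}\chi(s_j'/L),
\]
where $\chi_0$ is a fixed cutoff equal to $1$ near $y'(z_0)$. On $\{\|s\|_I\le R'\}$ we have $s_j'=s_j+O(R')$. For $L\gg R'$ the support of $G_Iv$ thus avoids the faces $j\notin I$, and $\beta=1$ on the part of $\supp v$ which occurs in the statement.

On $\{\|s\|_I\le R'\}$, the expressions $\d_{s_i}v$ and $\hbar^{-1}n_iv$, $i\in I$, are bounded combinations of each other, up to $O(\hbar)(|v|+|hDv|)$. For $j\notin I$ the operator $n_j'=r_0(dx_j',hD_{y'})$ commutes with $G^0$, and
\begin{equation}\label{nj}
n_j'v=n_jv+\sum_{i\in I}O(1)\,n_iv+O(\ell)(|v|+|hDv|).
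\end{equation}
These facts show that $G_I$ is bounded for $\nn\cdot$.

Let $v'=G_Iv$. Since $h^2=\ell^3$, a Taylor expansion of the metric gives
\begin{align*}
\ell^{-1}H(v,v')={}&\int\nabla_{s_I}v\cdot\nabla_{s_I}\bar v'+\sum_{i\in I}\int s_ir_i(hD_{y'}v,\overline{hD_{y'}v'})\\
&+\ell^{-1}\int r_0(y')(hD_{y'}v,\overline{hD_{y'}v'})+\Rm .
\end{align*}
In the first line the coefficients are frozen at $z_0$. There we may replace $hD_{y'}$ by $\eta_0$ modulo $\Rm$, because $[hD_{y'},G_I]=O(\hbar)$. By~\eqref{force}, the first line becomes $(v|\beta H_{K_I}G^0v)+\Rm$.

In the second line, the term in which no derivative falls on $\beta$ is real, since $G^0$ is self-adjoint and $r_0$ is independent of $s_I$. The other terms are bounded by
\[
CL^{-1}\hbar^{-1}\sum_{j\notin I}\|n_j'v\|_{L^2(\|s\|_I\le R',\,s_j\le L)}\,\|G^0\|\,\|v\|\le C\|G^0\|L^{-1/4}\nn v^2+\Rm ,
\]
where we used~\eqref{nj}. Multiply the inequality of Proposition~\ref{stark} by $\beta$ and integrate in $y'$. Its two error terms are at most $C_R\eps'\nn v^2+\Rm$. We choose first $\eps'$ small, then $L$ large.
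\end{proof}

\begin{proof}[Proof of Proposition~\ref{mourre}]
We take $\varphi=\varphi^1+\mu\sigma\Phi(z,s/\sigma)$ with $0<\mu<1$. By a), the field $\nabla\Delta\varphi$ is tangent to the faces. So in~\eqref{B} we can integrate the first term of~\eqref{ddX} by parts, with no boundary term. With \eqref{dX} and~\eqref{kappa} we obtain
\[
B(v,v)=2\ell^{-1}\sum\int\varphi_{ij}\,n_iv\,\overline{n_jv}+\int\big(F\cdot\nabla\varphi-\tfrac12\Delta^2\varphi\big)|v|^2+\Rm .
\]
On the support of $v$,
\[
F\cdot\nabla\varphi-\tfrac12\Delta^2\varphi=\sum_I\theta_I\,(F\cdot P_Ie)(z_0)+O(\mu+\sigma^{-3}+\rho),
\]
uniformly in the $L_l$. Call $I$ \emph{bad} if $F\cdot P_Ie\le0$ at $z_0$. The empty set is not bad, and a bad set satisfies $F\cdot Q_Ie>0$. Fix $\mu$ small and $\sigma$ large. The convexity of $\varphi^1$, Lemma~\ref{w2} and the bound $\|v\|_V^2\le C\|v\|^2+\Rm$ give
\[
B(v,v)\ge3c\nn v^2-C_1\sum_{I\text{ bad}}\int\theta_I|v|^2+\Rm ,
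\]
where $c,C_1>0$ do not depend on the $L_l$.

Let $\eps=2^{-k}c/C_1$. For $l=1,\dots,k$ in turn, $R_l$ is known. We apply Lemma~\ref{layer} with $R=R_l$ to the bad sets of cardinality $l$, and we take $L_l$ larger than the resulting numbers $L$. With $G=C_1\sum_{I\text{ bad}}G_I$, the left hand side in the proposition is at least $2c\nn v^2+\Rm$. We finally take $\rho$ and $h$ small.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition~\ref{escape}]
Take $\varphi$ and $G$ from Proposition~\ref{mourre}, and fix $\rho$ small. If $\mathcal U$, $\eps_0$ and $T$ are small, Lemma~\ref{packets} i) shows that $u(t)=e^{-itH/h}u_h$ is a $\rho$-packet at $(z_0,\xi_0)$ for $0\le t\le T$. By iii), $1_{|\Theta|\ge1}u(t)=\Oh$.

Let $w(\vartheta)=e^{-\lambda\vartheta}\chi(\vartheta)$, where $\chi\in C_0^\infty(\R)$ equals $1$ on $[-1,1]$, and let $v=w\est\Theta u$. The moderate function $w^{(j)}-(-\lambda)^jw$ is supported in $\{|\vartheta|\ge1\}$. Writing $u=\psi(H)u$ and using~\eqref{exp}, we get
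\[
w^{(j)}\est\Theta u=(-\lambda)^jv+\Oh\quad\text{in }V .
\]
In particular Lemma~\ref{packets} ii) applies to $v$. We may cut $v$ off to $\{|z-z_0|\le\rho_0\}$ with an error $\Oh$ in $V$. Since $\rho$ is small, Proposition~\ref{mourre} gives
\begin{equation}\label{pos}
B(v,v)+2\ell^{-1}\Im H(v,Gv)\ge\tfrac c2\nn v^2-\Oh .
\end{equation}

Now apply~\eqref{exp} with $S=H$, together with Lemma~\ref{higher}. For all $v'\in V$,
\[
(\d_tv|v')=-ih^{-1}H(v,v')-\lambda B(v,v')+\big(O(\hbar\lambda^2)\nn v+\Oh\big)\nn{v'} .
\]
Let $\mathcal E=\|v\|^2-2\lambda\hbar(Gv|v)$, so that $\mathcal E=(1+o(1))\|v\|^2$. Taking $v'=v$ and $v'=Gv$, and using $\hbar/h=1/\ell$, we find
\[
\mathcal E'=-2\lambda\big(B(v,v)+2\ell^{-1}\Im H(v,Gv)\big)+O(\hbar\lambda^2)\nn v^2+\Oh .
\]
By~\eqref{pos}, $\mathcal E'\le-\frac c2\lambda\mathcal E+\Oh$. Hence $\|v(t)\|\lesssim e^{-c\lambda t/4}\|v(0)\|+\Oh$.

By Lemma~\ref{packets} iii), both $u_h$ and $\tilde u_h$ are concentrated in $\{|\Theta|\le C\sqrt\eps\}$ modulo $\Oh$. Therefore $\|v(0)\|\lesssim e^{C\lambda\sqrt\eps}$, and
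\[
|(u(t)|\tilde u_h)|\lesssim e^{C\lambda\sqrt\eps}\|v(t)\|+\Oh\lesssim h^{p(ct/4-2C\sqrt\eps)}+\Oh .
\]
The constants $c$ and $C$ are independent of $p$. The result follows for $t\ge16C\sqrt\eps/c$.
\end{proof}

\section{Propagation results}\label{S5}

\subsection{Convexity along rays}
A ray is \emph{$k$-admissible} if the set of times it spends in $\D_1\cup\dots\cup\D_k$ has measure zero. Every ray is $0$-admissible.

\begin{lemma}\label{convex}
Let $q\in\D_k$, with $e=\sum a_i\nu_i$ as in Section~\ref{S2}, and let $\phi=\sum a_ix_i$. There are a neighborhood $U$ of $q$ and $c>0$ such that $\frac{d^2}{dt^2}\phi(z(t))\ge c$, in the sense of distributions, along every $k$-admissible ray in $U$.
\end{lemma}
\begin{proof}
Let $X_\eps=\sum\varphi_i^1(z,x/\eps)\nu_i$, with $\varphi^1$ given by Lemma~\ref{w1}. By (R2) the hyperbolic times are countable. By (R1), the functions $\phi$ and $X_\eps\cdot\xi$ are then Lipschitz along the ray. By~\eqref{dX} and convexity,
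\[
\frac d{dt}(X_\eps\cdot\xi)\ge\sum\varphi_i^1\nabla^2x_i(\xi,\xi)-C\sum|\nu_i\cdot\xi|\quad\text{a.e.}
\]
The right hand side is bounded uniformly in $\eps$.

Consider a time at which the ray is glancing and not diffractive, and let $I=\{i:x_i=0\}$. For $\eps$ small we have $\theta_I=1$, so $X_\eps=P_Ie$ and $X_\eps\cdot\xi=e\cdot\xi=d\phi/dt$. Let $\kappa_I$ be the curvature vector of the face $I$ at this point. By~\eqref{kappa},
\[
\sum\varphi_i^1\nabla^2x_i(\xi,\xi)=\nabla^2\phi(\xi,\xi)+Q_Ie\cdot\kappa_I .
\]
The last term is nonnegative, since $Q_Ie\in\mathcal C(K_I)$ and the point is not diffractive. If $U$ is small, $\nabla^2\phi(\xi,\xi)$ is close to $-e\cdot\kappa>0$ and the $\nu_i\cdot\xi$ are small. Almost every time is of this type, so we conclude by dominated convergence.
\end{proof}

The function $\phi$ is nonnegative and comparable to the distance to $Y$. A ray on which it is strictly convex therefore meets $Y$ at most once.

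\begin{lemma}\label{closed}
Let $O$ be relatively open in $\D_k$. The set of $(k-1)$-admissible rays which spend zero time in $O$ is closed under uniform limits. In particular, so is the set of $k$-admissible rays.
\end{lemma}
\begin{proof}
By induction, the limit is $(k-1)$-admissible. Suppose that it lies in $O$ at time $t_0$. Near $t_0$ the approximating rays are $k$-admissible. The inequality of Lemma~\ref{convex} passes to the limit, so $t_0$ is isolated among the times spent in $O$.
\end{proof}

\subsection{Propagation at diffractive points}
Let $\Box_+^{-1}$ be the forward solution operator. Let $q'\in\Sigma$ be earlier than $q\in\Sigma$. We say that $q'$ \emph{is connected to} $q$ if the following holds for every conic neighborhood $U'$ of $q'$. There are $f\in L^2$ and a b-pseudodifferential operator $A$ of order $0$, with $\WF'(A)\subset U'$ and kernel supported over the base of $U'$, such that $q\in\WF^\infty(\Box_+^{-1}Af)$.

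\begin{lemma}\label{source}
Let $u$ solve~\eqref{wave}, let $q\in\WF^r(u)$ and let $t'<t(q)$. Then some point of $\WF^r(u)\cap\{t=t'\}$ is connected to $q$.
\end{lemma}
\begin{proof}
Suppose not. We cover the compact set $\WF^r(u)\cap\{t=t'\}$ by finitely many neighborhoods $U'$ for which the condition fails. By (V), the other half of the characteristic set plays no role. Let $(A_\alpha)$ be a subordinate microlocal partition of unity near this set. Let $\chi(t)$ increase from $0$ to $1$ in a short interval around $t'$, and let $f=[\Box,\chi]u$. Then $\chi u=\Box_+^{-1}f$. If the interval is short enough, $(1-\sum A_\alpha)f$ has $r$ b-derivatives in $L^2$. By (V) and the choice of the $U'$, we get $q\notin\WF^r(u)$.
\end{proof}

\begin{proposition}\label{nolink}
Every point of $\D_k$ has a neighborhood $U$ such that no point of $\D_k\cap U$ is connected to a later point of $\D_k\cap U$.
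\end{proposition}
\begin{proof}
Let $q'=(t',z',\xi')$ and $q=(t'',z'',\xi'')$ be two such points. If $U$ is small, finite speed of propagation lets us work on $\Omega$, and Proposition~\ref{escape} applies. Choose $\eps$ with $\sqrt\eps\ll t''-t'$.

Let $A'$ and $A''$ have the form $\chi(z)\tilde\chi(hD_y)$. We take their symbols nonnegative, supported within distance $\eps$ of the values of $(z,hD_y)$ at $q'$ and $q$ respectively, and equal to $1$ near these values. Let $\psi_1$ be supported in $[1-\eps,1+\eps]$. By~\eqref{exp}, the operators $\psi_1(H)A'$, $\psi_1(H)A''^*$ and $\psi_1(H)(hD_{z_j})^*A''^*$ map bounded families in $L^2$ to $3\eps$-packets.

If $\psi_1=1$ on $\supp\psi$, we have
\begin{gather*}
e^{-it_1\sqrt P}\psi(H)=\int b(t_1,t_2)\,\psi_1(H)e^{-it_2H/h}\psi_1(H)\,dt_2,\\
b(t_1,t_2)=\frac1{2\pi h}\int e^{i(t_2E-t_1\sqrt E)/h}\psi(E)\,dE .
\end{gather*}
Here $b=O(h^{-1})$. For $t_1$ near $t''-t'$ and $t_2\notin[t_1/4,t_1]$, we have $b=O(h^\infty\est{t_2}^{-2})$ by nonstationary phase. Proposition~\ref{escape} holds for all packets, so
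\begin{equation}\label{half}
\|A''e^{-it_1\sqrt P}\psi(H)A'\|_{L^2\to V}=\Oh\quad\text{for $t_1$ near $t''-t'$.}
\end{equation}

Let $f_1=Af$, with $U'$ small compared with these cutoffs. Near $t''$, the solution $\Box_+^{-1}f_1$ coincides with
\[
u(t)=\int_\R P^{-1/2}\sin\big((t-t_1)\sqrt P\big)f_1(t_1)\,dt_1 .
\]
Let $\psi_2,\psi_3\ge0$ be supported close to $1$, with $\psi_2(1)>0$ and $\psi_3=1$ on $\supp\psi_2$. The spectral theorem gives
\[
\psi_2(-hD_t)u=\frac{ih}2\int e^{-i(t-t_1)\sqrt P}H^{-1/2}\psi_2(\sqrt H)\big(\psi_3(-hD_t)f_1\big)(t_1)\,dt_1 .
\]
Since $\WF'(A)\subset U'$, we may insert $A'$ and a time cutoff near $t'$ in front of $\psi_3(-hD_t)f_1$, with an error $\Oh$ in $L^1_tL^2$. By~\eqref{half}, $A''\psi_2(-hD_t)u=\Oh$ in $H^1$ for $t$ near $t''$.

Integrate against $h^{-n-1}dh$ over small $h$. We obtain a tangential operator of order $n$ which maps $u$ to $H^1$ near $t''$, and which is elliptic in a neighborhood of $q$ independent of $n$. Composed with a b-cutoff near $q$, it is a b-pseudodifferential operator. Hence $q\notin\WF^\infty(u)$.
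\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We prove by induction on $k$ that, for all solutions $u$ and all $r$, the set $\WF^r(u)$ is a union of $k$-admissible rays defined on $\R$. For $k=0$ this is (V). For $k=d$, Lemma~\ref{convex} then gives the theorem. Assume the statement for $k-1$.

\paragraph{Connected points.}
If $q'$ is connected to $q$, then a $(k-1)$-admissible ray joins $q'$ to $q$. Indeed, after the support of $Af$, the function $\Box_+^{-1}Af$ solves~\eqref{wave}. The induction hypothesis gives a $(k-1)$-admissible ray in its wave front set, going from a point $q''$ just after this support to $q$. Since the function vanishes in the past, (V) shows that a short ray joins $\WF'(A)$ to $q''$. Thus $q''\to q'$ as $U'$ shrinks. We conclude by (R3) and Lemma~\ref{closed}.

\paragraph{Short rays.}
Let $q\in\WF^r(u)\cap\D_k$, say with $t(q)=0$. We claim that $q$ is the endpoint of a $k$-admissible ray of positive length in $\WF^r(u)$.

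Choose a neighborhood $U$ of $q$ in which Lemma~\ref{convex} and Proposition~\ref{nolink} hold, and in which $\D_k$ is the whole glancing set over $Y$. Choose $T_1>0$ and a neighborhood $U_1$ of $q$ such that rays through $U_1$ stay in $U$ during a time $T_1$ in both directions. Suppose that the claim is false. By (R3) and Lemma~\ref{closed} we may shrink $U_1$ so that no $k$-admissible ray of length $T_1$ in $\WF^r(u)$ ends in $U_1$.

Choose $0<\delta<T_1$ such that every ray ending at $q$ lies in $U_1$ at time $-\delta$. By Lemma~\ref{source}, some $q'\in\WF^r(u)$ with $t(q')=-\delta$ is connected to $q$. A $(k-1)$-admissible ray $\gamma_+$ joins $q'$ to $q$. So $q'\in U_1$, and $q'\notin\D_k$ by Proposition~\ref{nolink}. By induction, $q'$ is also the endpoint of a $(k-1)$-admissible ray $\gamma_-$ of length $T_1$ in $\WF^r(u)$. This ray is not $k$-admissible, so it meets $\D_k$.

Concatenate $\gamma_-$ and $\gamma_+$. Let $(t_1,t_2)$ be the largest interval containing $-\delta$ on which this ray avoids $\D_k$. The ray is $k$-admissible on $[t_1,t_2]$, and it lies over $Y$ at both ends. Then $\phi$ is nonnegative, strictly convex, and zero at $t_1$ and $t_2$. This is impossible, and the claim is proved.

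\paragraph{Global rays.}
Let $q\in\WF^r(u)$ be arbitrary, with $t(q)=0$. The set $\Gamma$ of $(k-1)$-admissible rays $[-1,0]\to\WF^r(u)$ ending at $q$ is nonempty and compact. Let $O$ be relatively open in $\D_k$, with compact closure in $\D_k$. Let $t_*$ be the infimum of the $t$ such that some $\gamma\in\Gamma$ spends zero time in $O$ during $[t,0]$. By Lemma~\ref{closed} it is attained by some $\gamma$.

Suppose that $t_*>-1$. By minimality, $\gamma(t_*)\in\overline O\subset\D_k$. Going backward from $\gamma(t_*)$, we follow first the short ray constructed above, then any $(k-1)$-admissible ray in $\WF^r(u)$. This contradicts the definition of $t_*$. Hence $t_*=-1$.

Let $O$ exhaust $\D_k$ and apply Lemma~\ref{closed} again. We obtain a $k$-admissible element of $\Gamma$. Iteration and time reversal extend it to $\R$. This completes the induction.\qed

\subsection{Proof of Theorem~\ref{sharp}}
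Let $M$ be the product of the Euclidean simplex $\{s\in K:\sum s_i\le1\}$ and a circle, with the metric
\[
|ds|^2+b(s)^{-1}d\theta^2,\qquad b(s)=1+2\kappa\cdot s+|s|^2 .
\]
Since $\kappa\in K^*$, we have $b\ge1+|s|^2$. The circle $Y=\{s=0\}$ has curvature vector $\frac12\nabla b(0)=\kappa$.

On functions $e^{in\theta}\psi(s)$, the form of $P$ is a constant times $\int(|\nabla\psi|^2+n^2b|\psi|^2)b^{-1/2}ds$. Test functions supported near $0$ show that its lowest eigenvalue is $\omega_n^2=n^2(1+o(1))$. By Agmon's estimate, the normalized ground state $\psi_n$ is exponentially small in $H^1$ outside any neighborhood of $0$.

The solution $u=\sum_{n\ge1}n^{-2}e^{i(n\theta-\omega_nt)}\psi_n$ has finite energy. Away from $Y$ it is smooth in $t$ with values in $H^1$, but $\d_t^2u\notin L^2$. So its wave front set is nonempty and lies over $Y$. By (V) and (R2), it consists of rays which are glancing at all times.\qed

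\appendix

\section{Proof of Lemmas~\ref{w1} and~\ref{w2}, construction of weights}\label{AA}

Let $\mathfrak m$ be the convolution of the function $(t_I)_I\mapsto\max_It_I$ with a nonnegative mollifier of width $\sigma$, supported in $[-\sigma,\sigma]^{2^k}$. It is smooth and convex, and its derivatives of order $j\ge1$ are $O(\sigma^{1-j})$. Its first derivatives are nonnegative with sum $1$. Call $I$ \emph{active} if $t_I\ge\max t-2\sigma$. Locally $\mathfrak m$ depends only on the active variables.

For $\delta\ge0$ small and $0=A_0<A_1<\dots<A_k$ we set
\[
t_I=A_{|I|}+P_Ie\cdot s+\delta(\est{Q_Is}-1),\qquad\varphi=\mathfrak m(t),\qquad\theta_I=\d_I\mathfrak m(t).
\]
Then $t_I-t_\emptyset=A_{|I|}-b_I$, where $b_I=\sum_{i\in I}\lambda_i^Is_i-\delta(\est{Q_Is}-1)$. Since $e\in\mathcal C(K)$, on $K$ we have
\[
C_0^{-1}\|s\|_I\le b_I\le C_0\|s\|_I .
\]
Let $I$ be active at $s\in K$, and let $l=|I|$. Comparing $t_I$ with $t_\emptyset$, and with $t_{I\cup\{j\}}$ for $j\notin I$, we get
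\[
\|s\|_I\le R_l:=C_0(A_l+2\sigma),\qquad\|s\|_{I\cup\{j\}}\ge C_0^{-1}(A_{l+1}-A_l-2\sigma).
\]
We choose $A_{l+1}$ so that the last number exceeds both $R_l$ and $L_l$. Then $s_j\ge L_l$, which is the required support property.

The function $\varphi$ is convex. Near a point of $K$ with $s_j=0$, all active sets contain $j$. For these sets $t_I$ is invariant under the orthogonal reflection in $\{s_j=0\}$. So $\varphi$ and $\Delta\varphi$ are locally even, which gives a). The function $\varphi-e\cdot s$ depends locally only on $z$ and on those $s_i$ which are at most $R_k$, and all its derivatives are bounded. This gives b). With $\delta=0$ the $t_I$ are affine in $s$, and we obtain Lemma~\ref{w1}.

Now let $\varphi^0$ correspond to $\sigma=L_l=1$ and a small $\delta>0$. If $s_i<1$, all active sets contain $i$, and $Q_Is$ is bounded for these sets. Hence
\begin{equation}\label{hess}
(\varphi^0)''(\xi,\xi)\ge\delta\sum_I\theta_I\est{Q_Is}^{-3}|Q_I\xi|^2\ge c\,(\nu_i\cdot\xi)^2\quad\text{if }s_i<1 .
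\end{equation}
For $i\in I$ we have $\nu_i\cdot\nabla t_I=\delta s_i/\est{Q_Is}$. For $i\notin I$ we have
\[
\nu_i\cdot\nabla t_I=\nu_i\cdot P_Ie+O(\delta)=\lambda_i^{I\cup\{i\}}|P_I\nu_i|^2+O(\delta)\ge c .
\]
Thus $\nu_i\cdot\nabla\varphi^0\ge c\min(s_i,1)$. We set
\[
\Phi(z,s)=(1-2^{-1/2})\sum_{n\ge0}2^{n/2}\big(\varphi^0(z,2^{-n}s)-\varphi^0(z,0)\big).
\]
Property a) holds for each term. Only the terms with $s_i\le2^nR_k$ contribute to $\Phi_i-a_i$. This gives b) and the bound on $\nabla\Phi-e$. The lower bound on $\Phi''$ follows from~\eqref{hess}, applied for each $i$ to the least $n$ with $2^n>s_i$. The term $n=0$ gives the lower bound on $\nu_i\cdot\nabla\Phi$. This proves Lemma~\ref{w2}.\qed

\section{Proof of Proposition~\ref{stark}, the Stark operator on a cone}\label{AB}

A \emph{weak solution} belongs locally to the form domain and is tested against its compactly supported elements.

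\subsection{Reduction to the absence of eigenvalues}

\begin{lemma}\label{rage}
The operator $H_K$ is essentially self-adjoint. If its closure has no eigenvalue, the conclusion of Proposition~\ref{stark} holds.
\end{lemma}
\begin{proof}
Let $H_K^*u=Eu$ with $E\in\mathbb C$. Radial cutoffs $\chi$ map the domain of $\Delta$ into $\mathcal F$. Hence $|(\chi u|\Delta f)|\lesssim\|f\|_{H^1}$ on this domain, and $u$ is a weak solution. Caccioppoli's inequality on dyadic shells gives
\begin{equation}\label{cacc}
\est s^{-1/2}\nabla u\in L^2 .
\end{equation}
Testing with $\chi(s/R)u$, we get $\Im E\int\chi(s/R)|u|^2=O(R^{-1/2})$. So $u=0$ if $E\notin\R$, which proves the first assertion.

The second one is a form of the RAGE theorem. Consider the operators $i[H_K,G]$, where $G$ is self-adjoint, of finite rank, with range in $\mathcal F$. Let $S$ be a self-adjoint Hilbert--Schmidt operator orthogonal to all of them. Then $(SH_Kf|f')=(Sf|H_Kf')$ on the core $\mathcal F$, so $S$ commutes with the resolvent. An eigenspace of $S$ for a nonzero eigenvalue would be finite dimensional, and would contain an eigenvector of $H_K$. Thus $S=0$, and these commutators are dense among self-adjoint Hilbert--Schmidt operators.

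By Rellich's theorem there is a finite rank orthogonal projection $\Pi$ in $L^2(\{\|s\|\le R\})$ such that
\[
\int_{\|s\|\le R}|v|^2\le(\Pi v|v)+\eps\int_{\|s\|\le R}|\nabla v|^2 .
\]
Choose $G^0$ with $\|\Pi-i[H_K,G^0]\|\le\eps$. Both operators have kernels supported in $\{\|s\|\le R'\}^2$ for some $R'$. Since $(i[H_K,G^0]v|v)=2\Im(v|H_KG^0v)$, the result follows.
\end{proof}

We now prove, by induction on $k=\dim K$, that there is no eigenvalue. Let $u\in L^2$ be a real weak solution of $H_Ku=Eu$.

\subsection{A virial identity}
Let $\nabla f$ be tangent to the faces. Then $v=e^fu$ is a weak solution of
\begin{equation}\label{conj}
(-\Delta-q)v=w,\qquad q=F\cdot s+E+|\nabla f|^2,\qquad w=-2\nabla f\cdot\nabla v-v\Delta f .
\end{equation}
If $X$ is smooth, compactly supported and tangent to the faces, then
\begin{equation}\label{virial}
\int\big(2\nabla X(\nabla v,\nabla v)+v\nabla\dv X\cdot\nabla v+(X\cdot\nabla q)v^2\big)=\int w\,(2X\cdot\nabla v+v\dv X).
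\end{equation}
To see this, let $U_t$ be the unitary group generated by $X+\frac12\dv X$. Test~\eqref{conj} with $(U_t-U_{-t})v/t$, change variables in one of the two terms, and let $t\to0$.

Replacing $X$ by $\chi(s/R)X$, we extend~\eqref{virial} to bounded $X$, when $\nabla q$ is bounded, in two cases:
\begin{itemize}
\item $v\in H^1$, $w\in L^2$, and the derivatives of $X$ are bounded;
\item $v$, $\est s^{-1/2}\nabla v$ and $\est s^{1/2}w$ are in $L^2$, and the derivatives of $X$ are $O(\est s^{-1})$.
\end{itemize}

\subsection{Exponential decay}
We show that $e^{\tau|s|}u\in L^2$ for all $\tau>0$. Suppose that this fails for some $\tau$. Following~\cite{FH}, let
\[
f_n=\frac{\tau\est s}{1+\est s/n},\qquad v_n=\frac{e^{f_n}u}{\|e^{f_n}u\|}.
\]
Then $v_n\to0$ locally in $H^1$. We have $\nabla f_n=\alpha s$ with $0<\alpha\le\tau\est s^{-1}$. Moreover $|\Delta f_n|\le C\alpha$ and $|\nabla|\nabla f_n|^2|\le C\est s^{-1}$, uniformly in $n$. For fixed $n$, $\nabla f_n=O(\est s^{-2})$.

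Let $\omega=\est{\eps s}^{-1}$ and $X=\omega s$. Then $\nabla X\ge0$ and $|\dv X|+|\nabla\dv X|\le C\omega$. By~\eqref{cacc} we may use~\eqref{virial}, and the Cauchy--Schwarz inequality gives
\[
\int\omega(F\cdot s)v_n^2+2\int\omega\alpha|s\cdot\nabla v_n|^2\le C+C\int\omega|v_n||\nabla v_n| .
\]
Now test~\eqref{conj} with $\omega v_n$. Since $\int\omega w_nv_n=\int(\nabla\omega\cdot\nabla f_n)v_n^2$ is bounded,
\[
\int\omega|\nabla v_n|^2\le\int\omega(F\cdot s)v_n^2+C+C\int\omega|v_n||\nabla v_n| .
\]
The constants are independent of $n$ and $\eps$. We add the two inequalities and let $\eps\to0$:
\[
\|\nabla v_n\|+\|\alpha^{1/2}s\cdot\nabla v_n\|\le C .
\]
Since $\alpha\le\tau\est s^{-1}$ and $v_n\to0$ locally in $H^1$, it follows that $\|w_n\|\to0$.

Write $F=\sum F_j\nu_j$, and let $I_0=\{j:F_j\ne0\}$, which is not empty. Apply~\eqref{virial} with $X=\sum F_j\tanh(s_j/L)\d_{s_j}$. We obtain
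\[
\limsup_n\int\sum F_j^2\tanh(s_j/L)\,v_n^2\le C/L .
\]
For $L$ large, a fixed part of the mass therefore stays in $\{\|s\|_{I_0}\le L\}$. Let $J\supset I_0$ be maximal with the property that, for some $R$,
\begin{equation}\label{mass}
\limsup_n\int_{\|s\|_J\le R}v_n^2>0 .
\end{equation}
Since $v_n\to0$ locally, $J\ne\{1,\dots,k\}$. If $k=1$, this is already a contradiction.

Otherwise, note that $F\in N_J$ and $F\cdot Q_Je=F\cdot e>0$. By induction and Lemma~\ref{rage}, Proposition~\ref{stark} holds on $K_J$. It provides $G^0$ and $R'$ for this $R$ and any $\eps$. Let $\beta$ be a smooth cutoff depending only on $P_Js$, equal to $1$ if $\nu_j\cdot P_Js\ge L'+1$ for all $j\notin J$, and to $0$ if $\nu_j\cdot P_Js\le L'$ for some $j\notin J$. We take $L'\gg R'$.

Test~\eqref{conj} with $\beta G^0v_n$ and take the imaginary part. By maximality of $J$, the mass of $v_n$ in $\{\|s\|_J\le R',\ \beta\ne1\}$ tends to $0$. So the term containing $\nabla\beta$ tends to $0$. On $\{\|s\|_J\le R'\}$, the function $|\nabla f_n|^2$ differs from a function of $P_Js$ by $O(\est s^{-1})$, so its contribution also tends to $0$. We are left with
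\[
\Im(v_n|\beta H_{K_J}G^0v_n)\to0 .
\]
By Proposition~\ref{stark} on $K_J$, the left hand side of~\eqref{mass} is at most $C\eps$. As $\eps$ is arbitrary, this is a contradiction.

Hence $e^{\tau|s|}u\in L^2$ for all $\tau$. By Caccioppoli's inequality the same holds for $\nabla u$.

\subsection{A Carleman estimate}
Let $\Phi$ be given by Lemma~\ref{w2}, and let $v=e^{\tau\Phi}u$, which belongs to $H^1$. Apply~\eqref{virial} with $X=\nabla\Phi$. Its right hand side is $-\tau\|2\nabla\Phi\cdot\nabla v+v\Delta\Phi\|^2$. Therefore
\[
\int\Big(2\Phi''(\nabla v,\nabla v)+v\nabla\Delta\Phi\cdot\nabla v+\big(F\cdot\nabla\Phi+2\tau^2\Phi''(\nabla\Phi,\nabla\Phi)\big)v^2\Big)\le0 .
\]
By b), $|\nabla\Delta\Phi\cdot\nabla v|\le C\sum\est{s_i}^{-3/2}|\nu_i\cdot\nabla v|$. Using Lemma~\ref{w2} and $F\cdot e>0$, we find $C$ and $R$, independent of $\tau$, such that
\begin{equation}\label{carl}
\mathcal Q:=\int v^2+\sum_i\int\est{s_i}^{-3/2}\big(|\nu_i\cdot\nabla v|^2+\tau^2\min(s_i,1)^2v^2\big)\le C\sum_i\int_{s_i\le R}v^2 .
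\end{equation}

Let $0<\eta<1$. The integral of $v^2$ over $\{\eta\le s_i\le R\}$ is at most $C(\tau\eta)^{-2}\mathcal Q$. It remains to treat $\{s_i<\eta\}$. For $I\ni i$, let $X_I\in N_I$ satisfy $\nu_j\cdot X_I=\delta_{ij}$ for all $j\in I$. With the partition of unity associated with $\varphi^0$ in Appendix~\ref{AA}, set
\[
X=\min(s_i,\eta)\sum_{I\ni i}\theta_IX_I .
\]
This field is tangent to all faces, and $\dv X=1_{s_i<\eta}+O(\eta)$. Since $\|s\|_I$ is bounded on $\supp\theta_I$, we have $\|X\cdot\nabla v\|\le C\eta\mathcal Q^{1/2}$. From $\int\dv(v^2X)=0$ we deduce
\[
\int_{s_i<\eta}v^2\le C\eta\mathcal Q .
\]
Now~\eqref{carl} reads $\mathcal Q\le C(\eta+(\tau\eta)^{-2})\mathcal Q$. Taking $\eta$ small and then $\tau$ large, we get $v=0$. So there is no eigenvalue. This completes the induction, and Proposition~\ref{stark} follows from Lemma~\ref{rage}.\qed

\begin{thebibliography}{99}
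\bibitem{CR} \textsc{Cornilleau, P., Robbiano, L.,} Exponential stabilization of waves for the Zaremba boundary condition. arXiv:2110.05986.
\bibitem{FH} \textsc{Froese, R., Herbst, I.,} Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators. \textit{Comm. Math. Phys.}, 1982, \textbf{87}, 429--447.
\bibitem{Gr} \textsc{Graf, G. M.,} Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \textit{Comm. Math. Phys.}, 1990, \textbf{132}, 73--101.
\bibitem{HMS} \textsc{Herbst, I., M\o ller, J. S., Skibsted, E.,} Spectral analysis of $N$-body Stark Hamiltonians. \textit{Comm. Math. Phys.}, 1995, \textbf{174}, 261--294.
\bibitem{Ho} \textsc{H\"ormander, L.,} The analysis of linear partial differential operators III. Springer, Berlin, 1985.
\bibitem{Le} \textsc{Lebeau, G.,} Propagation des ondes dans les vari\'et\'es \`a coins. \textit{Ann. Sci. \'Ecole Norm. Sup.}, 1997, \textbf{30}, 429--497.
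\bibitem{Me} \textsc{Melrose, R. B.,} Microlocal parametrices for diffractive boundary value problems. \textit{Duke Math. J.}, 1975, \textbf{42}, 605--635.
\bibitem{MS} \textsc{Melrose, R. B., Sj\"ostrand, J.,} Singularities of boundary value problems I, II. \textit{Comm. Pure Appl. Math.}, 1978, \textbf{31}, 593--617, and 1982, \textbf{35}, 129--168.
\bibitem{MVW} \textsc{Melrose, R. B., Vasy, A., Wunsch, J.,} Diffraction of singularities for the wave equation on manifolds with corners. \textit{Ast\'erisque}, 2013, \textbf{351}.
\bibitem{Mo} \textsc{Mourre, E.,} Absence of singular continuous spectrum for certain self-adjoint operators. \textit{Comm. Math. Phys.}, 1981, \textbf{78}, 391--408.
\bibitem{Ph} \textsc{Pham, H.,} A simple diffractive boundary value problem on an asymptotically anti-de Sitter space. arXiv:1110.3101.
\bibitem{Tat} \textsc{Tataru, D.,} On the regularity of boundary traces for the wave equation. \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 1998, \textbf{26}, 185--206.
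\bibitem{Tay} \textsc{Taylor, M. E.,} Grazing rays and reflection of singularities of solutions to wave equations. \textit{Comm. Pure Appl. Math.}, 1976, \textbf{29}, 1--38.
\bibitem{Va} \textsc{Vasy, A.,} Propagation of singularities for the wave equation on manifolds with corners. \textit{Ann. of Math.}, 2008, \textbf{168}, 749--812; arXiv:math/0405431.
\bibitem{Ya} \textsc{Yafaev, D.,} Radiation conditions and scattering theory for $N$-particle Hamiltonians. \textit{Comm. Math. Phys.}, 1993, \textbf{154}, 523--554.
\end{thebibliography}
\end{document}
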